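\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\He}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\ii}{\mathrm i}
\newcommand{\Sim}{\operatorname{Sim}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Quasiconformal equivalence is neither formal nor smooth]{Quasiconformal equivalence of sub-Riemannian manifolds is neither formal nor smooth}
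\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the local quasiconformal type of an equiregular sub-Riemannian manifold is not determined by the Taylor series of its distribution, and that it does not determine the distribution up to diffeomorphism. Namely, we construct a Carnot group $\G$ and smooth manifolds whose distributions agree with that of $\G$ to infinite order at every point. Some of them are nowhere quasiconformally equivalent to $\G$. Others are bi-Lipschitz homeomorphic to $\G$, yet nowhere $C^1$ contactomorphic to it and without transitive local $C^1$ symmetries. This answers the local forms of two questions of Pansu in the negative. Moreover, classifying these manifolds is at least as hard as classifying all compact metric spaces up to bi-Lipschitz equivalence. The proofs rest on a description of all quasiconformal maps between the jet manifolds of certain linear equations on a Heisenberg group.
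\end{abstract}

\maketitle
\tableofcontents

\section{Overture}

\subsection{Overview of the results}
The tangent cone of an equiregular sub-Riemannian manifold is a quasiconformal invariant \cite{Pan89,MM95}. Le Donne, Ottazzi and Warhurst \cite{LOW} proved that it is not a complete one, even locally. This leaves the problem of finding what does classify these manifolds locally.

There are two natural candidates. The first is the Taylor series of the horizontal distribution, of which the tangent cone is the leading term. The second is the distribution itself, up to local diffeomorphism. In this paper we show that both candidates fail, and that no invariant of a very general kind can replace them. All of this happens for a single tangent cone.

We call a manifold {\em formally flat} if at every point, in suitable coordinates, its distribution agrees to infinite order with that of its tangent cone. Let $\cA$ be the space of real sequences $a=(a_\ell)_{\ell\ge1}$ with $a_\ell=O(\ell)$. Open sets are always assumed nonempty.

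\begin{theorem}\label{main}
There exist a Carnot group $\G$ of dimension $20$ and step $3$, and smooth equiregular sub-Riemannian structures $M_a$ on $\R^{20}$, for $a\in\cA$, such that $M_0=\G$ and the following hold.
\begin{itemize}
\item[{[\ref{main}.1]}] Each $M_a$ has tangent cone $\G$ at every point and is formally flat.
\item[{[\ref{main}.2]}] If $b-\mu a$ is bounded for some real $\mu\ne0$, then $M_a$ and $M_b$ are bi-Lipschitz homeomorphic. Otherwise, no open subset of $M_a$ is quasiconformally equivalent to an open subset of $M_b$.
\item[{[\ref{main}.3]}] If there is a $C^1$ contact map between open subsets of $M_a$ and $M_b$, then $b-\mu a$ tends to zero for some real $\mu\neq0$.
\item[{[\ref{main}.4]}] If $a$ does not tend to zero, then every $C^1$ contact map between open subsets of $M_a$ preserves the first five coordinates.
\end{itemize}
\end{theorem}

Taking $a_\ell=\ell$, we rule out the first candidate.

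\begin{corollary}\label{cor-formal}
There exists a formally flat sub-Riemannian manifold with constant tangent cone, no open subset of which is quasiconformally equivalent to an open subset of that cone.
\end{corollary}

Thus the conclusion of \cite{LOW} persists after one adds to the tangent cone all differential invariants of the distribution, of all orders. Bounded sequences rule out the second candidate.

\begin{corollary}\label{cor-smooth}
For every $\varepsilon>0$ there is a continuum of smooth equiregular sub-Riemannian manifolds that are $(1+\varepsilon)$-bi-Lipschitz homeomorphic to $\G$, and that are nowhere locally $C^1$ contactomorphic to $\G$ or to one another. They are bi-Lipschitz homogeneous, but their local $C^1$ contact maps have no open orbit.
\end{corollary}

The exact criterion [\ref{main}.2] also measures the difficulty of the classification. In the next statement, structures on $\R^{20}$ are given by orthonormal frames, with the $C^\infty$ topology.

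\begin{corollary}\label{cor-borel}
Let $E$ be a $\sigma$-compact equivalence relation on a Polish space, or the bi-Lipschitz equivalence of compact metric spaces. There is a Borel map $x\mapsto M_{a(x)}$ such that $M_{a(x)}$ and $M_{a(y)}$ are bi-Lipschitz homeomorphic if $xEy$, and nowhere locally quasiconformally equivalent otherwise. In particular, local quasiconformal equivalence of manifolds with tangent cone $\G$ is not Borel reducible to the orbit relation of any Borel action of a Polish group.
\end{corollary}

This excludes complete invariants, assigned in a Borel way, such as sequences of real numbers or isomorphism classes of finite dimensional Lie algebras or of countable structures.

The manifolds in Corollary~\ref{cor-smooth} still carry a transitive action of a Lie group by nonsmooth maps. Our second theorem shows that even this can fail, and for polynomial data.

\begin{theorem}\label{homog}
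There is a sub-Riemannian structure $M_*$ on $\R^{20}$, with a polynomial orthonormal frame and with tangent cone $\G$, such that any point can be sent to any other by a local real analytic contact map. However, no open subset of $M_*$ is quasiconformally equivalent to an open subset of a sub-Riemannian manifold on which a finite dimensional local Lie group acts smoothly and transitively by contact maps.
\end{theorem}

Both theorems come from a rigidity statement, Theorem~\ref{rigid}. To each linear equation $Pv=g$ in a certain class on the five dimensional Heisenberg group we attach a manifold $M(P,g)$. We prove that every quasiconformal map between such manifolds comes from an affine change of the unknown and a similarity of the base. For a particular left invariant operator $\cL$, it follows that quasiconformal flatness of $M(\cL,g)$ amounts to solving $\cL h=g$ with bounded third horizontal derivatives. Flatness in the $C^1$ sense requires continuous third derivatives, whereas formal flatness only requires power series. Small divisors separate the three conditions.

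\subsection{State of the art}
How much of a distribution can be recovered from its distance is a basic theme of Gromov's survey \cite{Gro}. In his notes on that survey, Pansu asks two questions about equiregular manifolds \cite[Questions 1 and 2]{Pan16}. Does a quasiconformal homeomorphism imply the existence of a diffeomorphism matching the distributions? Does quasiconformal homogeneity imply the existence of a transitive action of a finite dimensional Lie group preserving the distribution?

Read globally, both questions meet topological obstructions already for Riemannian manifolds, as exotic spheres and surfaces of genus two show. What is specific to sub-Riemannian geometry is their local form, which to our knowledge was open. Corollary~\ref{cor-smooth} answers both local questions, and Theorem~\ref{homog} answers the second in the real analytic category. See \cite{LD} for bi-Lipschitz homogeneity in the case where a Lie group is assumed to act.

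The example of \cite{LOW} is a nilpotent group whose tangent cone has finite dimensional Tanaka prolongation. For such cones, which are called rigid, smooth equivalence is governed by differential invariants \cite{Tan}. Contact maps of rigid Carnot groups are smooth if they are $C^2$ \cite{OW} or even $C^1$ \cite{Lel}, and the same was conjectured for quasiconformal maps in \cite{KMX20}. Nonrigid groups may have many nonsmooth quasiconformal maps, see \cite{Xie,KMX21}. Those maps, however, relate structures that are smoothly equivalent anyway. In another direction, Le Donne and Young \cite{LY} showed that a manifold with constant tangent cone is covered, up to a null set, by countably many bi-Lipschitz images of subsets of that cone. Hence it matters that our statements concern open sets.

Several of our ingredients have a history. Guillemin and Sternberg \cite{GS} used Lewy's unsolvable equation to separate formal from smooth equivalence of $G$-structures, and Corollary~\ref{cor-formal} carries their idea to quasiconformal maps. Jet spaces were studied as Carnot groups in \cite{War} and, over a Carnot base, in \cite{NGW}. Nonsmooth shears of jet spaces appear in \cite{Xie}, and Theorem~\ref{rigid} is a quasiconformal relative of the classical Lie--B\"acklund theorem. The role of diophantine conditions in the solvability of operators such as $\cL$ was found by M\"uller and Ricci \cite{MR}. Testing against approximate solutions of the adjoint equation goes back to H\"ormander \cite{Hor}. We need a version of this test with a uniform constant, which we prove directly. Finally, in Theorem~\ref{homog} we conjugate a group action into a space whose maps are known, as is done in \cite{LOW}.

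Our construction has limits. The structure constants of $\G$ involve a number obtained from Baire's theorem, and the distributions in Corollaries~\ref{cor-formal} and~\ref{cor-smooth} are not real analytic. We do not decide whether real analytic examples of those two phenomena exist. Nor do we treat the large scale problem discussed in \cite{LOW}.

\subsection{Structure of the paper}
Section~\ref{notation} collects the notation and the known facts on quasiconformal maps that we use. In Section~\ref{jets} we define the manifolds $M(P,g)$, compute their tangent cone and state Theorem~\ref{rigid}. In Section~\ref{counter} we deduce all the results above from that theorem and from Proposition~\ref{packets}. These two statements are proved in Sections~\ref{sec-rigid} and~\ref{sec-packets}, respectively.

\section{Notation and preliminaries}\label{notation}

\subsection{Sub-Riemannian manifolds}
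Smooth means $C^\infty$. A sub-Riemannian manifold $M$ carries a smooth bracket generating distribution $\cH$ with a smooth scalar product, and the associated length distance. Let $\cH^k$ be spanned by the brackets of length at most $k$ of horizontal vector fields. The manifold is {\em equiregular} if each $\cH^k$ has constant rank. In this case $\g(m)=\bigoplus_k\cH^k_m/\cH^{k-1}_m$ is a stratified Lie algebra. The corresponding Carnot group is the tangent cone at $m$ \cite{Mit}, and we consider it up to isomorphism.

\begin{definition}
An equiregular manifold is {\em formally flat} if every point $m$ has a neighborhood with a smooth open embedding into the tangent cone at $m$, such that the image of $\cH$ and the horizontal distribution of the cone have the same Taylor series at the image of $m$.
\end{definition}

\subsection{Contact and quasiconformal maps}
A {\em contact map} is a $C^1$ diffeomorphism between open sets that matches the horizontal distributions. Such maps are locally bi-Lipschitz. We call a homeomorphism $f$ between open sets {\em quasiconformal} if
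$$
\limsup_{t\to0}\frac{\sup\{d(f(m),f(m')):d(m,m')\le t\}}{\inf\{d(f(m),f(m')):d(m,m')\ge t\}}
$$
is a locally bounded function of $m$. Asking only for local bounds strengthens the nonequivalence statements. For the following facts see \cite{MM95,MM00}, together with \cite{HK} and the account in \cite{CCLO}.

\begin{theorem}[Margulis--Mostow, Heinonen--Koskela]\label{MM}
Among open subsets of equiregular manifolds of dimension at least two, inverses and compositions of quasiconformal maps are quasiconformal. If $f$ is such a map, then for almost every $m$ there is a strata preserving isomorphism $df(m):\g(m)\to\g(f(m))$, and the following hold.
\begin{itemize}
\item[{[\ref{MM}.1]}] For every smooth function $\phi$ and smooth horizontal vector field $W$, the weak derivative $W(\phi\circ f)$ is locally integrable and equals $d\phi(df(m)W_m)$ almost everywhere.
\item[{[\ref{MM}.2]}] The ratio of the extreme singular values of $df(m)|_{\cH_m}$ is locally essentially bounded.
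\end{itemize}
\end{theorem}

\subsection{The Heisenberg group}
Let $\He=\R^5$ be the Heisenberg group, with points $x=(x_1,\dots,x_4,t)$ and left invariant vector fields $T=\partial_t$ and
\begin{align*}
X_1&=\partial_{x_1}-\tfrac12x_2T,& X_2&=\partial_{x_2}+\tfrac12x_1T,\\
X_3&=\partial_{x_3}-\tfrac12x_4T,& X_4&=\partial_{x_4}+\tfrac12x_3T.
\end{align*}
Then $[X_i,X_j]=\omega_{ij}T$, where $\omega$ is the standard symplectic matrix with $\omega_{12}=\omega_{34}=1$. Balls refer to the distance for which the $X_i$ are orthonormal. For a number $\theta\in(1,2)$, to be chosen in Proposition~\ref{packets}, set
$$
\kappa=\operatorname{diag}(\kappa_1,\dots,\kappa_4)=\operatorname{diag}(1,1,-\theta,-\theta),\qquad \cL=\sum_i\kappa_iX_i^2 .
$$

Let $K$ be the group of block diagonal matrices $A=\operatorname{diag}(A_1,A_2)$ with $\det A_1=\det A_2$ and $A_1,A_2\in\lambda\,{\rm O}(2)$ for some $\lambda>0$. Each $A\in K$ defines an automorphism of $\He$, acting by $A$ on $(x_1,\dots,x_4)$ and by $\det A_1$ on $t$. Let $\Sim$ be the Lie group generated by these automorphisms and the left translations. For $\sigma\in\Sim$ with factor $\lambda$, a function $g$ and a differential operator $P$, we put
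$$
g^\sigma=\lambda^2\,g\circ\sigma,\qquad P^\sigma v=\big(P(v\circ\sigma^{-1})\big)^\sigma .
$$
Since $A\kappa A^T=\lambda^2\kappa$, we have $\cL^\sigma=\cL$.

Derivatives of nonsmooth functions are taken in the weak sense. For an open set $V\subset\He$, let $\Lambda(V)$ be the space of continuous real functions $h$ such that all $X_ih$ and $X_iX_jh$ are continuous and all $X_iX_jX_kh$ are locally bounded. We write $\nabla^3h$ for the array of the latter, with the maximum norm. For $B\subset V$ we set
$$
[h]_B=\max_{i,j,k}\ \inf_{c\in\R}\|X_iX_jX_kh-c\|_{L^\infty(B)} .
$$
Finally, $\|h\|_{C^N}$ is the largest supremum norm of $X_{i_1}\cdots X_{i_k}h$ with $0\le k\le N$.

We use two standard consequences of mollification. A continuous function $h$ on $\He$ with all $|X_ih|\le1$ is $2$-Lipschitz. If the $X_ih$ are continuous, then the chain rule holds for $h$ along horizontal curves.

\section{Manifolds of jets}\label{jets}

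\subsection{Definition of the manifolds}
Let
$$
J=\{(x,u,p,r)\in\He\times\R\times\R^4\times\R^{4\times4}:\ r-r^T\in\R\omega\},
$$
with projection $\pi:J\to\He$, and define $\tau(r)$ by $r-r^T=\tau(r)\omega$. The jet of a function $v$ at $x$ is
$$
{\rm j}v(x)=\big(x,\,v(x),\,(X_iv(x))_i,\,(X_iX_jv(x))_{ij}\big)\in J .
$$
Every point of $J$ is the jet of a polynomial. Over the origin one may take $u+\sum p_ix_i+\frac12\sum r_{ij}x_ix_j+\tau(r)t$, and elsewhere one translates. A tangent vector to $J$ is {\em horizontal} if its projection to $\He$ is horizontal and it satisfies
\begin{equation}\label{cartan}
du=\sum_ip_i\,dx_i,\qquad dp_j=\sum_ir_{ij}\,dx_i\quad(j=1,\dots,4).
\end{equation}

\begin{definition}
Let $P=\cL+\sum_{i=1}^4c_iX_i+c_0$, where $c_0,\dots,c_4$ are smooth real functions on $\He$, and let $g$ be another such function. We set
$$
M(P,g)=\Big\{(x,u,p,r)\in J:\ \tr(\kappa r)+\sum_ic_ip_i+c_0u=g\Big\},
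$$
with the distribution of the horizontal vectors tangent to it.
\end{definition}

To obtain coordinates, consider the ten dimensional space
$$
S=\{s\in\R^{4\times4}:\ s-s^T\in\R\omega,\ \tr(\kappa s)=0\}.
$$
Let $E_{ij}$ be the matrix units. On $M(P,g)$ we can write
$$
r=q+\rho E_{11},\qquad q\in S,\qquad \rho=g-c_0u-\sum_ic_ip_i .
$$
Fix an orthonormal basis of $S$. Then $(x,u,p,q)$ identifies $M(P,g)$ with $\R^{20}$. In these coordinates the distribution is spanned by
$$
D_i=X_i+p_i\partial_u+\sum_jr_{ij}\partial_{p_j}\qquad(i=1,\dots,4)
$$
and by the derivatives $Y_s$ with respect to $q$ in the directions $s\in S$. We declare the $D_i$ and the $Y_s$, for $s$ in the chosen basis, to be orthonormal.

We shall use the following fact several times:
\begin{equation}\label{onto}
\{s^T\xi:s\in S\}=\R^4\qquad\text{for every }\xi\in\R^4\setminus\{0\}.
\end{equation}
Indeed, any vector is $s\xi$ for some symmetric $s$. The nondegenerate form $\kappa$ does not vanish on a hyperplane of $\R^4$, so there is $w\perp\xi$ with $w^T\kappa w\ne0$. Adding a multiple of $ww^T$ to $s$, we achieve $\tr(\kappa s)=0$.

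\subsection{Examples of maps}
Let $V\subset\He$ be open, $\sigma\in\Sim$, $h\in\Lambda(V)$, and let $\mu$ be smooth and nowhere zero on $V$. The formula
$$
f_{\sigma,\mu,h}\big({\rm j}v(x)\big)={\rm j}\big((\mu v+h)\circ\sigma^{-1}\big)(\sigma x)
$$
defines a homeomorphism between open subsets of $J$. If $h$ is smooth, it is a diffeomorphism that preserves horizontal vectors, by the Leibniz and chain rules. It carries the part of $M(P,g)$ over $V$ onto the part of $M(P',g')$ over $\sigma(V)$ provided that
\begin{equation}\label{conditions}
(P')^\sigma(\mu v)=\mu Pv\ \text{ for all }v,\qquad (P')^\sigma h=(g')^\sigma-\mu g .
\end{equation}
If $c_i'$ are the coefficients of $(P')^\sigma$, the first identity is equivalent to
\begin{equation}\label{gauge}
2\kappa_iX_i\mu=(c_i-c_i')\mu\quad(i=1,\dots,4),\qquad (P')^\sigma\mu=c_0\mu .
\end{equation}
We call $\Sigma_h=f_{\id,1,h}$ a {\em shear}.

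\begin{lemma}\label{shear}
Let $h\in\Lambda(\He)$ have $\nabla^3h$ bounded and $Ph$ smooth. Then the shear $\Sigma_h:M(P,g)\to M(P,g+Ph)$ is bi-Lipschitz with constant $1+C\|\nabla^3h\|_\infty$, where $C$ is absolute.
\end{lemma}

\begin{proof}
The shear fixes $x$ and adds to $q$ the matrix $(X_iX_jh)_{ij}-(\cL h)E_{11}$, which is a $C\|\nabla^3h\|_\infty$-Lipschitz function of $x$. The chain rule for $h$ and for the $X_jh$ shows that \eqref{cartan} is preserved along horizontal curves. The speed of such a curve is $(\sum_i\dot x_i^2+|\dot q|^2)^{1/2}$, so lengths grow at most by the stated factor. The same applies to the inverse $\Sigma_{-h}$.
\end{proof}

There are no other quasiconformal maps, as we prove in Section~\ref{sec-rigid}. A {\em box} is a product of open intervals in the coordinates $(x,u,p,q)$.

\begin{theorem}\label{rigid}
Let $U\subset M(P,g)$ be a box, $V=\pi(U)$, and let $f$ be a quasiconformal map of $U$ onto an open subset of $M(P',g')$. Then $f=f_{\sigma,\mu,h}$ on $U$, where $\sigma\in\Sim$, the function $\mu$ is smooth and nowhere zero on $V$, $h\in\Lambda(V)$, and \eqref{conditions} holds. If $f$ is $C^1$, then $\nabla^3h$ is continuous.
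\end{theorem}

\subsection{The tangent cone}
Set $\widetilde T=T+\tau(q)\partial_u$. On $M(P,g)$ one computes
\begin{equation}\label{brackets}
\begin{aligned}
{}[Y_s,D_i]&=\textstyle\sum_js_{ij}\partial_{p_j},\qquad [Y_s,\widetilde T]=\tau(s)\partial_u,\\
[D_i,D_j]&=\omega_{ij}\widetilde T+(\delta_{j1}D_i\rho-\delta_{i1}D_j\rho)\,\partial_{p_1},\\
[\partial_{p_j},D_i]&=\delta_{ij}\partial_u-\delta_{i1}c_j\partial_{p_1},\qquad
[\widetilde T,D_i]=\delta_{i1}(\widetilde T\rho)\,\partial_{p_1}.
\end{aligned}
\end{equation}
By \eqref{onto}, the bundle $\cH^2$ is spanned by $\cH$, $\widetilde T$ and the $\partial_{p_j}$, while $\cH^3$ is the whole tangent bundle. So $M(P,g)$ is equiregular.

On $M(\cL,0)$ we have $\rho=0$, and the brackets not listed in \eqref{brackets} vanish. The fields then span a stratified Lie algebra $\g$ with strata
$$
V_1={\rm span}\{D_i,Y_s\},\qquad V_2={\rm span}\{\widetilde T,\partial_{p_j}\},\qquad V_3=\R\,\partial_u .
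$$
Its elements have polynomial flows, and a basis of $\g$ is a global frame of the simply connected manifold $\R^{20}$. Hence $\G:=M(\cL,0)$ is a Carnot group with Lie algebra $\g$.

\begin{lemma}\label{CK}
Let $m\in M(P,g)$ and $x=\pi(m)$. There is a smooth function $h$ on $\He$ such that ${\rm j}h(x)=m$ and $Ph-g$ vanishes to infinite order at $x$. If $P$ and $g$ are real analytic, there is an analytic solution of $Ph=g$ near $x$ with ${\rm j}h(x)=m$.
\end{lemma}

\begin{proof}
Take a polynomial $h_0$ with ${\rm j}h_0(x)=m$, so that $g-Ph_0$ vanishes at $x$. The coefficient of $\partial_{x_1}^2$ in $P$ is $1$. Hence $Ph_1=g-Ph_0$ has a formal power series solution at $x$ with zero Cauchy data on the hyperplane through $x$ where $x_1$ is constant. This series has no terms of degree at most two. Realize it by a smooth function using Borel's lemma, and put $h=h_0+h_1$. In the analytic case use the Cauchy--Kovalevskaya theorem instead.
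\end{proof}

\begin{lemma}\label{cone}
For every $m\in M(P,g)$ there is a strata preserving isomorphism $\g(m)\to\g$ that sends $Y_s$ to $Y_s$, and $D_i$ to $D_i$ modulo the $Y_s$. Moreover, $M(\cL,g)$ is formally flat.
\end{lemma}

\begin{proof}
Take the smooth function $h$ of Lemma~\ref{CK}. The contact map $\Sigma_{-h}$ preserves the $Y_s$ and commutes with $\pi$. Using it, we may assume that $m=(x,0,0,0)$ and that $g$ vanishes to infinite order at $x$. Then all $D_i\rho$ vanish at $m$, and the first assertion follows from \eqref{brackets}. If $P=\cL$, the frame differs from that of $\G$ only by the term $g\,\partial_{p_1}$ in $D_1$. This proves the second assertion.
\end{proof}

\section{The counterexamples}\label{counter}

\subsection{A family of equations}
We need functions $\psi$ that have unit size in $\Lambda$ but almost solve $\cL\psi=0$, together with test functions that detect them. It is essential that the constant $C_0$ below does not depend on the accuracy.

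\begin{proposition}\label{packets}
There exist $\theta\in(1,2)$ and $C_0>0$ with the following property. For every ball $B\subset\He$, every integer $N\ge1$ and every $\eta>0$, there are real functions $\psi,v\in C_c^\infty(B)$ such that
$$
\|\nabla^3\psi\|_\infty\le1,\qquad\|\cL\psi\|_{C^N}\le\eta,\qquad\int\psi\,\cL v=1,
$$
and
\begin{equation}\label{test}
\Big|\int h\,\cL v\Big|\le C_0\,[h]_B\qquad\text{for all }h\in\Lambda(B).
\end{equation}
\end{proposition}

The proof is in Section~\ref{sec-packets}. We fix such a $\theta$, and with it the group $\G$.

Choose balls $B_1,B_2,\dots$ such that every open subset of $\He$ contains the closure of one of them. Inside each $B_j$ choose pairwise disjoint balls $B_{j,\ell}$, $\ell\ge1$. Enumerate all pairs as $(j_n,\ell_n)$, $n\ge1$, with $\ell_n\le n$. Write $\Sim$ as an increasing union of compact sets $\Sim_n$.

By induction on $n$, we first pick a ball $U_n\subset B_{j_n,\ell_n}$ of radius at most $2^{-n}$ such that
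\begin{equation}\label{past}
[\psi_k\circ\sigma]_{U_n}\le2^{-n}\qquad\text{for }k<n\text{ and }\sigma\in\Sim_n .
\end{equation}
This is possible because the functions $\nabla^3(\psi_k\circ\sigma)$ involved are equicontinuous. We then take $\psi_n,v_n\in C^\infty_c(U_n)$ as in Proposition~\ref{packets}, with
\begin{equation}\label{future}
\|\cL\psi_n\|_{C^n}\le2^{-n}\Big(1+\sum_{k<n}\|v_k\|_{L^1}\Big)^{-1}.
\end{equation}
For $a\in\cA$ we put $\hat a_n=2^{-j_n}a_{\ell_n}$ and define
$$
g_a=\sum_n\hat a_n\,\cL\psi_n,\qquad M_a=M(\cL,g_a).
$$
Since $\hat a_n=O(n)$, the series converges in every norm $\|\cdot\|_{C^N}$. As $T=[X_1,X_2]$, the function $g_a$ is smooth.

\subsection{A necessary condition for equivalence}

\begin{lemma}\label{criterion}
Let $a,b\in\cA$, $\sigma\in\Sim$ and $\mu\in\R\setminus\{0\}$. Suppose that $h\in\Lambda(V)$ solves $\cL h=g_b^\sigma-\mu g_a$ on an open set $V$. If $\sigma=\id$, then $b-\mu a$ is bounded. If $\sigma\ne\id$, then $a$ and $b$ are bounded. When $\nabla^3h$ is continuous, the sequences in question tend to zero.
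\end{lemma}

\begin{proof}
We claim that, as $n\to\infty$,
\begin{equation}\label{diagonal}
\int g_b^\sigma\,v_n=\hat b_n\int(\psi_n\circ\sigma)\,\cL v_n+o(1).
\end{equation}
Indeed, the left hand side is the sum over $k$ of
$$
\hat b_k\int(\cL\psi_k)^\sigma\,v_n=\hat b_k\int(\psi_k\circ\sigma)\,\cL v_n .
$$
By \eqref{future}, a term with $k>n$ is $O(k2^{-k})$. Once $\sigma\in\Sim_n$, a term with $k<n$ is $O(k2^{-n})$, by \eqref{test} and \eqref{past}. The claim follows. It also applies to $a$ and the identity, giving $\int g_av_n=\hat a_n+o(1)$.

Choose $j$ with $\overline{B_j}\subset V$. If $\sigma\neq\id$, then $\sigma$ moves some point of $V$, because it is an affine map of $\R^5$. In that case we also require $\sigma(B_j)\cap B_j=\emptyset$. For each $\ell$ let $n$ be the index of the pair $(j,\ell)$. The integral on the right of \eqref{diagonal} is $1$ if $\sigma=\id$ and $0$ otherwise. Testing the equation with $v_n$, we find
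$$
\int h\,\cL v_n=o(1)+2^{-j}\begin{cases}b_\ell-\mu a_\ell&\text{if }\sigma=\id,\\ -\mu a_\ell&\text{if }\sigma\ne\id,\end{cases}
$$
as $\ell\to\infty$. The left hand side is at most $C_0[h]_{U_n}$ in absolute value. This quantity is bounded, and it tends to zero if $\nabla^3h$ is continuous.

It remains to treat $b$ when $\sigma\ne\id$. The function $h'=-\mu^{-1}h\circ\sigma^{-1}$ solves $\cL h'=g_a^{\sigma^{-1}}-\mu^{-1}g_b$ on $\sigma(V)$, so the same argument applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Clearly $M_0=\G$, and [\ref{main}.1] is Lemma~\ref{cone}.

Suppose that $b-\mu a$ is bounded, with $\mu\neq0$, and set
$$
h=\sum_n(\hat b_n-\mu\hat a_n)\psi_n .
$$
The function $\psi_n$ is supported in a ball of radius $2^{-n}$ and $\|\nabla^3\psi_n\|_\infty\le1$. Hence $\|\psi_n\|_{C^2}=O(2^{-n})$, and the series converges in $\|\cdot\|_{C^2}$. For fixed $j$, the functions $\psi_n$ with $j_n=j$ have disjoint supports. Since $\sum_j2^{-j}=1$, the partial sums, and therefore $h$, satisfy
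\begin{equation}\label{size}
\|\nabla^3h\|_\infty\le\sup_\ell|b_\ell-\mu a_\ell| .
\end{equation}
Moreover $\cL h=g_b-\mu g_a$. Multiplication of $(u,p,q)$ by $\mu$ is a bi-Lipschitz map from $M_a$ onto $M(\cL,\mu g_a)$. By Lemma~\ref{shear}, the shear $\Sigma_h$ is a bi-Lipschitz map from the latter onto $M_b$.

Conversely, let $f$ be a quasiconformal map between open subsets of $M_a$ and $M_b$. On any box in its domain, Theorem~\ref{rigid} gives $f=f_{\sigma,\mu,h}$. By \eqref{gauge} the function $\mu$ is constant, and by \eqref{conditions} Lemma~\ref{criterion} applies. Thus $b-\mu a$ is bounded if $\sigma=\id$, and $b-a$ is bounded otherwise. This completes [\ref{main}.2].

If $f$ is a $C^1$ contact map, these sequences tend to zero, which gives [\ref{main}.3]. If in addition $a=b$ does not tend to zero, then $\sigma=\id$ on every box. Hence $\pi\circ f=\pi$, which is [\ref{main}.4].
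\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-smooth}]
Take $a=\eta\,(1,s,1,s,\dots)$, with $s\in[0,1]$ and a small fixed $\eta>0$. By \eqref{size} and Lemma~\ref{shear}, the manifold $M_a$ is $(1+C\eta)$-bi-Lipschitz homeomorphic to $\G$. In particular it is bi-Lipschitz homogeneous. The other assertions follow from [\ref{main}.3] and [\ref{main}.4].
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-borel}]
On the compact space $\prod_{\ell\ge1}\{0,\dots,\ell-1\}$ consider the relation of having bounded difference. Rosendal \cite{Ros} proved that every $\sigma$-compact equivalence relation on a Polish space is Borel reducible to it, and that so is the bi-Lipschitz equivalence of compact metric spaces.

Send a point $a$ of this product to $a^*=(1,a_1,2,a_2,3,a_3,\dots)\in\cA$. Then $b^*-\mu a^*$ is bounded if and only if $\mu=1$ and $b-a$ is bounded. The map $a\mapsto g_{a^*}$ is continuous, since the defining series converges uniformly in $a$. So the first assertion follows from [\ref{main}.2].

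For the second, recall that eventual equality of sequences in the Cantor set is a $\sigma$-compact relation. By a theorem of Kechris and Louveau \cite{KL}, it is not Borel reducible to the orbit relation of any Borel action of a Polish group.
\end{proof}

\subsection{A locally homogeneous example with no Lie group}
Let $\beta=x_1\,dx_3$ and
$$
P_*=\sum_i\kappa_i\big(X_i+\beta(X_i)\big)^2=\cL-2\theta x_1X_3-\theta x_1^2,\qquad M_*=M(P_*,0).
$$

\begin{proof}[Proof of Theorem~\ref{homog}]
The frame of $M_*$ is polynomial, and its tangent cone is $\G$ by Lemma~\ref{cone}. For $y\in\He$ and $s\in\R$, the data
\begin{equation}\label{magnetic}
\sigma(x)=yx,\qquad\mu(x)=e^{s-y_1x_3}
\end{equation}
and $h=0$ satisfy \eqref{conditions}. The resulting analytic contact maps are transitive on the set $\{u=0,\,p=0,\,r=0\}$. By Lemma~\ref{CK}, every point is sent into this set by a local analytic shear. This proves the first assertion.

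Under composition, the pairs \eqref{magnetic} form a six dimensional Lie group $\widetilde\He$, with product
$$
(y,s)(y',s')=(yy',\,s+s'-y_1y_3').
$$
In its Lie algebra $\partial_s$ is central, and the bracket of any lifts of $X_3$ and $X_1$ is $\partial_s$.

Suppose that the second assertion fails. Let $\Gamma$ be the local Lie group and $\mathfrak k$ its Lie algebra. Conjugating, we obtain a continuous local action of $\Gamma$ by quasiconformal maps near a point $m\in M_*$. On a fixed box around $m$, each $\gamma$ near the identity acts as some $f_{\sigma_\gamma,\mu_\gamma,h_\gamma}$. The data depend continuously on $\gamma$, since they can be read off from the induced map
$$
(x,u)\mapsto\big(\sigma_\gamma x,\ \mu_\gamma(x)u+h_\gamma(x)\big).
$$

We claim that $(\sigma,\mu)=(\sigma_\gamma,\mu_\gamma)$ has the form \eqref{magnetic}. The operator $P_*^\sigma$ is obtained from $P_*$ by replacing $\beta$ with $\sigma^*\beta$. So \eqref{gauge} says that $d\log|\mu|-\beta+\sigma^*\beta$ vanishes on horizontal vectors. Its differential $\sigma^*d\beta-d\beta$ therefore restricts on horizontal vectors to a multiple of $\omega$. The matrix $A\in K$ of $\sigma$ is block diagonal, so this differential has no $dx_1\wedge dx_2$ component, and it must vanish. Thus $A$ fixes $dx_1\wedge dx_3$, which forces $A$ to be diagonal with entries $\pm1$. By continuity, $A$ is the identity and $\mu>0$ for $\gamma$ near the identity. Now \eqref{gauge} gives the claim.

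We have obtained a continuous, hence smooth, local homomorphism $\Gamma\to\widetilde\He$. Let $\Theta$ be its differential and $\n=\ker\Theta$, an ideal of codimension at most six. By transitivity, $\Theta(\mathfrak k)$ projects onto the Lie algebra of $\He$. Hence there is a commutator $\xi_0=[\xi_3,\xi_1]$ in $\mathfrak k$ with $\Theta(\xi_0)=\partial_s$.

The local subgroup $\exp\n$ acts by shears, and on it $\gamma\mapsto h_\gamma(x)$ is a continuous local homomorphism to $\R$. So for small $\xi\in\n$ we have $h_{\exp\xi}=h_\xi$, where $h_\xi$ depends linearly on $\xi$. Conjugation of shears gives
\begin{equation}\label{conj}
h_{\Ad_\gamma\xi}\circ\sigma_\gamma=\mu_\gamma h_\xi
\end{equation}
on a fixed neighborhood of $\pi(m)$, for $\gamma$ near the identity. Let $\n_0$ consist of those $\xi\in\n$ for which $h_\xi$ vanishes near $\pi(m)$. By \eqref{conj}, it is an ideal of $\mathfrak k$. Taking $\gamma=\exp(s\xi_0)$ in \eqref{conj}, we see that ${\rm ad}\,\xi_0$ is the identity on $\n/\n_0$. But it is a commutator, so its trace is zero. Therefore $\n=\n_0$.

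It follows that $\exp\n$ fixes $m$. The isotropy algebra of the original smooth transitive action thus has codimension at most six. This is absurd, because the manifold has dimension $20$.
\end{proof}

\section{Rigidity of quasiconformal maps}\label{sec-rigid}

\subsection{Automorphisms of the tangent cone}
We identify $S$ with the subspace $\{Y_s\}$ of $V_1$, and write $D_\xi=\sum_i\xi_iD_i$.

\begin{lemma}\label{aut}
Every strata preserving automorphism $\Phi$ of $\g$ preserves $S$, and there is $A\in K$ such that $\Phi D_\xi\in D_{A\xi}+S$ for all $\xi$.
\end{lemma}

\begin{proof}
If $W\in V_1\setminus S$, then $\dim[W,V_1]\ge4$ by \eqref{onto}. On the other hand, $\dim[Y_s,V_1]$ is the rank of $s$. The space $S$ is spanned by the matrices
$$
E_{ij}+E_{ji}\ \ (i\ne j),\qquad\kappa_iE_{11}-E_{ii}\ \ (i\neq1),\qquad E_{12}+E_{34},
$$
which have rank two. Hence $S$ is the span of the $W\in V_1$ with $\dim[W,V_1]\le2$, and $\Phi$ preserves it. Let $A$ be the matrix of the map induced on $V_1/S$.

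The map $\Phi$ also preserves $[S,V_1]={\rm span}\{\partial_{p_j}\}$. The bracket modulo this space gives $A^T\omega A=\nu_1\omega$, with $\nu_1\ne0$. Next, we have
$$
[[Y_s,D_\xi],D_{\xi'}]=(\xi^Ts\,\xi')\,\partial_u ,
$$
and this is unchanged if elements of $S$ are added to $D_\xi$ and $D_{\xi'}$. Hence $A^T(\Phi s)A$ is a fixed nonzero multiple of $s$, and so $A^TSA=S$. The symmetric matrices in $S$ form the hyperplane $\tr(\kappa s)=0$. It follows that $A\kappa A^T=\nu_2\kappa$, with $\nu_2\neq0$.

Together, these relations give $A\kappa\omega A^{-1}=(\nu_2/\nu_1)\kappa\omega$. Taking determinants we find $\nu_2=\pm\nu_1$. So $A$ commutes with
$$
(\kappa\omega)^2=-\operatorname{diag}(1,1,\theta^2,\theta^2).
$$
As $\theta>1$, we conclude that $A=\operatorname{diag}(A_1,A_2)$. The two relations now read $\det A_j=\nu_1$ and $A_jA_j^T=\nu_2I$, which means that $A\in K$.
\end{proof}

\subsection{Proof of Theorem~\ref{rigid}}
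By Theorem~\ref{MM} and Lemmas~\ref{cone} and~\ref{aut}, for almost every $m\in U$ there is $A(m)\in K$ such that
\begin{equation}\label{df}
df(m)S=S,\qquad df(m)D_\xi\in D_{A(m)\xi}+S .
\end{equation}
We shall use repeatedly that the smooth vector fields annihilating a given function in the weak sense are closed under brackets and under multiplication by smooth functions.

\smallskip
{\em Step 1: the map on the base.}
Let $F_j=x_j\circ f$. By \eqref{df} and [\ref{MM}.1], we have $Y_sF_j=0$ and $D_iF_j=A_{ji}$. In particular, $F_1$ and $F_2$ are annihilated by the $Y_s$, by $D_3$ and by $D_4$. They are then annihilated by the $[Y_s,D_3]$, hence by all $\partial_{p_j}$ because of \eqref{onto}, and by $[\partial_{p_3},D_3]=\partial_u$. It follows that they are annihilated by $X_3$, $X_4$ and $T=[X_3,X_4]$. As $U$ is a box, $(F_1,F_2)$ depends only on $(x_1,x_2)$, and $A_1$ is its weak Jacobian matrix. In the same way, using $D_2$ and $D_1$, the pair $(F_3,F_4)$ depends only on $(x_3,x_4)$ and has Jacobian matrix $A_2$.

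The determinants of $A_1$ and $A_2$ agree and depend on different variables. So they equal a nonzero constant. By Weyl's lemma, $F_1+\ii F_2$ or its conjugate is holomorphic in $x_1+\ii x_2$, with derivative of constant modulus. Hence $A_1$ is constant, and so is $A_2$.

Let $\sigma\in\Sim$ have matrix $A$ and satisfy $\sigma\circ\pi=\pi\circ f$ at one point. The first four components of these two maps then agree on $U$. Along a horizontal field $W$, both of their last components have derivative $\frac12\sum_{j,k}\omega_{jk}F_j\,WF_k$. The difference of the last components is therefore constant, and $\pi\circ f=\sigma\circ\pi$.

The map $f_{\sigma,1,0}$ is a smooth contact map from $M((P')^\sigma,(g')^\sigma)$ onto $M(P',g')$. Composing with its inverse, we assume from now on that $\sigma=\id$.

\smallskip
{\em Step 2: the map on the fibers.}
Write $f=(x,\phi,(\phi_j),(\phi_{ij}))$ in the coordinates $(x,u,p,r)$ of $J$. By \eqref{df} and \eqref{cartan},
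\begin{equation}\label{contact}
Y_s\phi=0,\qquad Y_s\phi_j=0,\qquad D_i\phi=\phi_i,\qquad D_i\phi_j=\phi_{ij}.
\end{equation}
Thus $[Y_s,D_i]\phi=0$, and $\phi$ is a continuous function of $(x,u)$ alone. Since $f$ takes values in $M(P',g')$, we have
$$
\sum_i\kappa_iD_i^2\phi+\sum_ic_i'D_i\phi+c_0'\phi=g'.
$$
Expanding, and using $\tr(\kappa r)=\rho$, we obtain the weak identity
\begin{multline*}
\Big(\sum_i\kappa_ip_i^2\Big)\partial_u^2\phi+\sum_ip_i\big(2\kappa_iX_i+c_i'-c_i\big)\partial_u\phi\\
+P'\phi+(g-c_0u)\partial_u\phi-g'=0,
\end{multline*}
where $P'$ acts in the variable $x$. The left hand side is a polynomial in $p$ whose coefficients are generalized functions of $(x,u)$. So each coefficient vanishes.

The quadratic term gives $\phi=\mu(x)u+h(x)$, with $\mu$ and $h$ continuous on $V$. The other terms give \eqref{gauge} and $P'h=g'-\mu g$. By \eqref{gauge}, each $X_i\mu$ is a smooth multiple of $\mu$, and hence so is $T\mu$. Therefore $\mu$ is smooth, and it vanishes either everywhere or nowhere. The first case would confine the open set $f(U)$ to the graph $\{u=h(x)\}$. So $\mu$ is nowhere zero, and \eqref{conditions} holds.

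\smallskip
{\em Step 3: the regularity of $h$.}
By \eqref{contact},
$$
X_jh=\phi_j-D_j(\mu u),\qquad X_iX_jh=\phi_{ij}-D_iD_j(\mu u).
$$
These functions are continuous, and $f$ is given by the formula defining $f_{\id,\mu,h}$. In particular $df(m)Y_s=\mu Y_s$. By [\ref{MM}.2], all of $df(m)|_{\cH_m}$ is then locally bounded, and so are the functions $D_k\phi_{ij}$. Since $X_kX_iX_jh$ differs from $D_k\phi_{ij}$ by a smooth function, we get $h\in\Lambda(V)$. For the same reason, $\nabla^3h$ is continuous when $f$ is $C^1$. \qed

\section{Small divisors}\label{sec-packets}

In this section $\theta$ varies in $(1,2)$, and functions may be complex valued.

\subsection{Explicit eigenfunctions}
Put $z_1=x_1+\ii x_2$, $z_2=x_3+\ii x_4$ and
$$
Z_1=X_1-\ii X_2,\qquad Z_2=X_3-\ii X_4,\qquad\zeta=t+\tfrac{\ii}4|z|^2 .
$$
Let $\cO$ be the space of functions $F(\zeta)=\int e^{\ii s\zeta}\varphi(s)\,ds$ with $\varphi\in C_c^\infty(0,\infty)$. Differentiation is a bijection of $\cO$. For $F\in\cO$ and a multi-index $\alpha$, the function $z^\alpha F=z^\alpha F(\zeta)$ is a Schwartz function on $\R^5$. Indeed, it is a partial Fourier transform of $z^\alpha\varphi(s)e^{-s|z|^2/4}$. From $Z_j\zeta=0$ and $\bar Z_j\zeta=\ii z_j$ we get
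\begin{equation}\label{ladder}
Z_j(z^\alpha F)=2\alpha_j\frac{z^\alpha}{z_j}F,\qquad\bar Z_j(z^\alpha F)=\ii z_jz^\alpha F',\qquad T(z^\alpha F)=z^\alpha F'.
\end{equation}
Since $2\cL=Z_1\bar Z_1+\bar Z_1Z_1-\theta(Z_2\bar Z_2+\bar Z_2Z_2)$, it follows that
\begin{equation}\label{eigen}
\cL(z^\alpha F)=\ii d\,z^\alpha F',\qquad d=(2\alpha_1+1)-\theta(2\alpha_2+1).
\end{equation}

The next lemma is the source of the uniform constant.

\begin{lemma}\label{flat}
There is an absolute constant $C_1$ such that, whenever $\alpha_1\ge\alpha_2\ge6$, there is a nonzero $F\in\cO$ for which $\Psi=z^\alpha F$ satisfies
$$
\|\nabla^3\Psi\|_\infty\,\|Z_1^3\Psi\|_{L^1}\le C_1\|Z_1^3\Psi\|_{L^2}^2 .
$$
\end{lemma}

\begin{proof}
Fix a nonzero $F_0\in\cO$ once and for all, and let $F(\zeta)=e^{\ii\zeta}F_0(\varepsilon\zeta)$, which belongs to $\cO$. On the closed upper half-plane, $F_0$ and each of its derivatives are $O((1+|\zeta|)^{-2})$. Use $t'=\varepsilon t$ as a variable in place of $t$. This multiplies both sides of the desired inequality by the same factor. Set $e_n(w)=|w|^ne^{-|w|^2/4}$ for $w\in\C$. For every multi-index $\beta$ and every $k\ge0$, we have
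$$
|z^\beta F^{(k)}(\zeta)|\longrightarrow e_{\beta_1}(z_1)\,e_{\beta_2}(z_2)\,|F_0(t')|\qquad(\varepsilon\to0)
$$
in $L^1$, $L^2$ and $L^\infty$. It is therefore enough to compare the limiting norms.

For $n\ge1$ one computes
$$
\|e_n\|_\infty=(2n/e)^{n/2},\quad\|e_n\|_{L^1}=2^{n+2}\pi\,\Gamma(\tfrac n2+1),\quad\|e_n\|_{L^2}^2=2^{n+1}\pi\,n!\,.
$$
By Stirling's formula, $\|e_n\|_\infty\|e_n\|_{L^1}/\|e_n\|_{L^2}^2$ is bounded independently of $n$. This gives the inequality with $\|Z_1^3\Psi\|_\infty$ in place of $\|\nabla^3\Psi\|_\infty$.

Moreover, $\|e_{n+1}\|_\infty/\|e_n\|_\infty$ lies between $\sqrt{2n}$ and $\sqrt{2n+2}$. Apply to $\Psi$ a word of length three in the $Z_j$ and $\bar Z_j$. By \eqref{ladder}, each letter with index $j$ multiplies the limiting supremum norm by a factor comparable to $\sqrt{\alpha_j}$, with absolute constants. As $\alpha_2\le\alpha_1$, the word $Z_1^3$ dominates all the others up to an absolute constant. Every $X_iX_jX_k$ is a fixed combination of such words, and the lemma follows.
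\end{proof}

\subsection{Proof of Proposition~\ref{packets}}
We begin with a remark on scaling. Let $\sigma\in\Sim$ be a dilation of factor $\lambda\le1$ followed by a translation. Replace $B,\psi,v$ by
$$
\sigma(B),\qquad\lambda^3\psi\circ\sigma^{-1},\qquad\lambda^{-7}v\circ\sigma^{-1}.
$$
Since $\sigma$ multiplies volumes by $\lambda^6$, all the required properties are preserved, except that $\eta$ becomes $\lambda^{1-N}\eta$.

Let $C_0=3(16C_1+1)$. Let $\Omega_N$ be the set of $\theta\in(1,2)$ for which $\psi$ and $v$ exist with this $C_0$, with $B$ the unit ball and with $\eta=1/N$. By scaling, any $\theta\in\bigcap_N\Omega_N$ proves the proposition. The numbers
$$
\theta_0=\frac{2\alpha_1+1}{2\alpha_2+1}\in(1,2),\qquad\alpha_1\ge\alpha_2\ge6,
$$
are dense in $(1,2)$. By Baire's theorem, it suffices to show that $\Omega_N$ contains a punctured neighborhood of each $\theta_0$.

Fix $N$ and $\alpha$. Take $\Psi$ from Lemma~\ref{flat}, normalized by $\|\nabla^3\Psi\|_\infty=\frac12$, and set $k=\overline{Z_1^3\Psi}/\|Z_1^3\Psi\|_{L^2}^2$. Then
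\begin{equation}\label{dual}
\int k\,Z_1^3\Psi=1,\qquad\|k\|_{L^1}\le2C_1 .
\end{equation}
By \eqref{ladder}, we can write $\bar k=z_1^{-3}z^\alpha F_1''$ with $F_1\in\cO$. Define Schwartz functions $k_1$ and $w$ by $\bar k_1=z_1^{-3}z^\alpha F_1$ and $\bar w=z^\alpha F_1''$. None of these functions depends on $\theta$. By \eqref{ladder} and \eqref{eigen},
\begin{equation}\label{exact}
T^2k_1=k,\qquad\cL w=-d\,Z_1^3k_1,\qquad\cL\Psi=\ii d\,T\Psi,
\end{equation}
where $d=(2\alpha_2+1)(\theta_0-\theta)$.

We now let $\theta\to\theta_0$ with $\theta\ne\theta_0$, and put $R=|d|^{-1/N}$. Fix a real function $\chi\in C_c^\infty$ supported in the unit ball and equal to $1$ near the origin. Let $\chi_R$ be its dilate supported in the ball $B_R$ of radius $R$. Define
$$
\Psi_R=\chi_R\Psi,\qquad v_R=d^{-1}T^2(\chi_Rw).
$$
Multiplying a fixed Schwartz function by $\chi_R-1$ makes each of its Schwartz seminorms decay faster than any power of $R$, and hence of $|d|$. By \eqref{exact} we therefore have
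\begin{equation}\label{psiR}
\|\nabla^3\Psi_R\|_\infty\to\tfrac12,\qquad\|\cL\Psi_R\|_{C^N}=O(|d|).
\end{equation}
For the same reason, the function
\begin{align*}
\mathcal E&=d^{-1}\cL(\chi_Rw)+Z_1^3(\chi_Rk_1)\\
&=d^{-1}\cL\big((\chi_R-1)w\big)+Z_1^3\big((\chi_R-1)k_1\big)
\end{align*}
tends to zero in the Schwartz space. It has compact support in $B_R$. Since $T$ is central, integration by parts gives
\begin{equation}\label{parts}
\int h\,\cL v_R=\int Z_1^3h\cdot T^2(\chi_Rk_1)+\int h\,T^2\mathcal E .
\end{equation}
With $h=\Psi_R$, this and \eqref{dual} show that $\int\Psi_R\,\cL v_R\to1$.

Now let $h\in\Lambda(B_R)$. The operator $Z_1^3$ is a sum of eight words $X_iX_jX_k$ with coefficients of modulus one, and $T^2(\chi_Rk_1)$ has mean zero. So the first term on the right of \eqref{parts} is at most $8[h]_{B_R}\|T^2(\chi_Rk_1)\|_{L^1}$ in modulus. The operator $T^2=[X_1,X_2]^2$ is a signed sum of four words of length four. Moving three letters onto $h$ leaves a function $X_i\mathcal E$, which has mean zero. So the second term is at most $4[h]_{B_R}\max_i\|X_i\mathcal E\|_{L^1}$. By \eqref{dual}, for $\theta$ close to $\theta_0$ we obtain
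$$
\Big|\int h\,\cL v_R\Big|\le(16C_1+1)\,[h]_{B_R}\qquad\text{for all }h\in\Lambda(B_R).
$$

For such $\theta$, either the real or the imaginary part of $\Psi_R$ is a function $\psi$ for which $c=\int\psi\,\cL v_R$ has modulus at least $\frac13$. Let $v$ be the real part of $v_R/c$. In view of \eqref{psiR}, the pair $\psi,v$ has all the required properties on $B_R$, with the constant $C_0$ and with $\eta=O(|d|)=O(R^{-N})$. Scaling to the unit ball turns this into $\eta=O(R^{-1})$. Hence $\theta\in\Omega_N$ for all $\theta\ne\theta_0$ close enough to $\theta_0$, as required. \qed

\end{document}
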